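\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ep}{\epsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{Definition}{Definition}
\newtheorem{rem}{Remark}
\newenvironment{pf}{\paragraph{\bf Proof}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Coalescing KPZ Fixed Points}
\author{Claude}
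\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The height functions of the asymmetric simple exclusion process can be coupled by giving an independent clock to every site and every height. Dauvergne and Zhang \cite{DZ} asked for the scaling limit of this coupling. We construct the limit and prove convergence to it for every asymmetry. It is a monotone flow of KPZ fixed points that is not driven by a directed landscape. Ordered profiles evolve in independent landscapes, with paths absorbed by the profile below, and this rule determines the whole flow. The step from ordered to arbitrary profiles rests on comparison with stationary Brownian solutions, as in \cite{Pi}.
\end{abstract}

\section{Introduction}

Consider a one-dimensional interface that grows by local random rules, at a speed that depends nonlinearly on its slope. Kardar, Parisi and Zhang \cite{KPZ} predicted that at time $t$ it fluctuates by $t^{1/3}$ and is correlated over distances $t^{2/3}$, whatever the rules are. The Markov process expected in the limit, the KPZ fixed point, was constructed by Matetski, Quastel and Remenik \cite{MQR}. Dauvergne, Ortmann and Vir\'ag \cite{DOV} then constructed the directed landscape, a random metric on the space-time plane which drives the KPZ fixed point from all initial profiles at once. Aggarwal, Corwin and Hegde \cite{ACH1,ACH2} proved that the asymmetric simple exclusion process (ASEP), in its basic coupling, converges to this system.

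The basic coupling attaches a clock to each site. One may instead attach clocks to particles or to holes. One may also give an independent clock to each pair (site, height), so that two interfaces move independently wherever they are apart and together wherever they agree. This last coupling is a standard tool for mixing times \cite{La}. Dauvergne and Zhang \cite{DZ} showed that the directed landscape is the only coupling of KPZ fixed points that is monotone, has independent increments and commutes with vertical shifts. They deduced that a family of couplings with periodic clock arrays, including the site, particle and hole couplings, converge to it. For independent clocks they predicted a different limit, driven by a three-dimensional noise, and posed its construction as Problem 1.8 of \cite{DZ}. To our knowledge no limit theorem was available for this coupling, even for two totally asymmetric interfaces.

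We solve this problem (Theorems \ref{Conv}, \ref{Char} and \ref{Props} in Section \ref{results}). The limit is an analogue, for interfaces, of Arratia's coalescing Brownian motions \cite{Ar}. For ordered profiles we find an explicit formula. Profiles that cross can be sorted, evolved for a time $\delta$ and unsorted, and the main task is to show that the crossings cause an error $o(\delta)$. Here we use the method of Pimentel \cite{Pi}, which goes back to \cite{CaPi}: run stationary Brownian solutions with opposite drifts in the same landscape as a given profile, trap the increments of the profile between theirs, and control differences of solutions by first moments. From \cite{DZ} we borrow the exchange of thin time slabs, the use of jointly stationary initial data in that exchange, and the practice of turning inequalities into identities by matching marginals. The independence of the two sides of the Brownian bound was exploited earlier, on the lattice, in \cite{BBS}.

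\section{Main Results}\label{results}

\subsection{The Directed Landscape and Monotone Flows}

We recall some facts from \cite{DOV,DV}. The directed landscape $\cL(x,s;y,t)$, $s<t$, is a random continuous function. It has independent increments over disjoint time intervals, and
$$\cL(x,r;y,t)=\max_z\{\cL(x,r;z,s)+\cL(z,s;y,t)\}\quad\mbox{for }r<s<t\,.$$
Its law has translation, reflection, shear and 1:2:3 scaling symmetries, and it is the limit of exponential last-passage percolation. The length $\cL(\pi)$ of a continuous path is the infimum of $\sum_j\cL(\pi(t_j),t_j;\pi(t_{j+1}),t_{j+1})$ over partitions of its time interval. Length is additive under concatenation, and any $(x,s)$ and $(y,t)$ with $s<t$ are joined by a geodesic, that is, a path of length $\cL(x,s;y,t)$. By Corollary 10.7 of \cite{DOV}, for all $v=(x,s;y,t)$,
\begin{equation}\label{Shape}
\Big|\cL(v)+\frac{(x-y)^2}{t-s}\Big|\leq C_\cL\,(t-s)^{1/3}\log^{4/3}\Big(\frac{2(\|v\|+2)}{t-s}\Big)\log^{2/3}(\|v\|+2)\,,
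\end{equation}
where $C_\cL$ has moments of all orders.

Let $\cS$ be the set of lower semicontinuous $f:\R\to[-\infty,\infty)$, not identically $-\infty$, with $f(x)\leq C(1+|x|)$ for some $C$. Let $\cC\subset\cS$ consist of the real continuous functions. The narrow wedge $\fd_x$ is $0$ at $x$ and $-\infty$ elsewhere, and $\cN$ is the countable set of finite maxima of functions $\fd_x+u$ with $x,u\in\Q$. We write $f|_I$ for the function equal to $f$ on $I$ and to $-\infty$ elsewhere. Put
$$f\cL_{s,t}(y):=\sup_x\{f(x)+\cL(x,s;y,t)\}\,.$$
The KPZ fixed point started from $f$ is the field $(y,t)\mapsto f\cL_{0,t}(y)$. For $f\in\cC$ it is continuous on $\R\times[0,\infty)$. For $g\in\cN$ we write $g\prec f$ if $g(x)<f(x)$ whenever $g(x)>-\infty$. The next definition is essentially the hypothesis of Theorem 1.3 of \cite{DZ}, with shift commutativity removed.

\begin{Definition}
A monotone flow is a family of random functions $\Phi_{s,t}g\in\cC$, indexed by $g\in\cN$ and rational $s<t$, with the following properties.
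\begin{itemize}
\item Marginals: $\Phi_{s,t}g$ has the law of $g\cL_{s,t}$.
\item Independent increments: the maps $\Phi_{s_j,t_j}$ are independent if the intervals $(s_j,t_j)$ are disjoint.
\item Monotonicity: almost surely, $g\leq g'$ implies $\Phi_{s,t}g\leq\Phi_{s,t}g'$, and $g\prec\Phi_{r,s}g'$ implies $\Phi_{s,t}g\leq\Phi_{r,t}g'$.
\end{itemize}
We extend $\Phi_{s,t}$ to an order preserving map on $\cS$ by
\begin{equation}\label{Ext}
\Phi_{s,t}f:=\sup\{\Phi_{s,t}g\,:\,g\in\cN,\ g\prec f\}\,.
\end{equation}
\end{Definition}

\subsection{ASEP with Independent Clocks}

Fix $p\geq0$. A height function is a map $h:\ZZ\to\ZZ$ with steps $\pm1$ and $h(0)$ even. For $x+a$ even, let $Q^-(x,a)$ and $Q^+(x,a)$ be independent Poisson processes of rates $p+1$ and $p$. When $Q^-(x,h(x))$ rings and $x$ is a local maximum, $h(x)$ decreases by $2$. When $Q^+(x,h(x))$ rings and $x$ is a local minimum, $h(x)$ increases by $2$. In any bounded time interval infinitely many sites on each side hear no ring, so finitely many solutions can be constructed together, one ring at a time. The dynamics preserves the order of height functions. The basic coupling is defined in the same way, with clocks $\Pi^\pm(x)$ that do not depend on the height. It preserves order and also commutes with even vertical shifts.

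We interpolate linearly in space and always view a solution in the coordinates
$$\fh^\ep(x,t):=\ep^{1/2}h_{2\ep^{-3/2}t}(2\ep^{-1}x)+\ep^{-1}t\,.$$
Let $\Phi^\ep_{s,t}$ be the evolution of rescaled height functions from time $s$ to time $t$ under the independent clocks. For $g\in\cN$, let $g^\ep$ be the smallest rescaled height function above $g$ at the starting time. For $f\in\cC$, we say that rescaled height functions $f^\ep$ approximate $f$ if $f^\ep\to f$ locally uniformly and $\sup_xf^\ep(x)/(1+|x|)$ stays bounded. We allow random data independent of the clocks, and then ask for convergence in probability and a tight supremum.

\begin{thm}\label{Conv}
There is a monotone flow $\cK$, whose law does not depend on $p$, with the following property. Take finitely many rational $s_i<t_i$ and $y_i$, and $f_i\in\cC\cup\cN$ with approximations $f_i^\ep$ as above. Then for every $p\geq0$,
$$\lim_{\ep\to0}\big(\Phi^\ep_{s_i,t_i}f_i^\ep(y_i)\big)_i\stackrel{dist.}{=}\big(\cK_{s_i,t_i}f_i(y_i)\big)_i\,.$$
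\end{thm}

\begin{rem}
Nothing changes if $\Q$ is replaced by a larger countable subfield of $\R$. The convergence therefore holds at arbitrary real times and locations.
\end{rem}

\subsection{The Absorption Rule}

Let $f\in\cC$ and let $H:\R\times[0,\infty)\to\R$ be continuous. The running height of a path $\pi:[0,t]\to\R$ is
$$\ell_\pi(r):=f(\pi(0))+\cL(\pi|_{[0,r]})\,.$$
We say that $\pi$ survives if $\inf_{r\in[0,t]}\{\ell_\pi(r)-H(\pi(r),r)\}>0$, and we set
\begin{equation}\label{Absorb}
\cT(f,H,\cL)(y,t):=H(y,t)\vee\sup\{\ell_\pi(t)\,:\,\pi\mbox{ survives and }\pi(t)=y\}\,.
\end{equation}
As a supremum of a Borel function over a Polish space, this is universally measurable.

\begin{thm}\label{Char}
Let $f_1\leq\dots\leq f_k$ be in $\cC$ and let $\cL^1,\dots,\cL^k$ be independent directed landscapes. At each step, the recursion
\begin{equation}\label{Rule}
\fh_1(\cdot,t)=f_1\cL^1_{0,t}\,,\qquad\fh_i=\cT(f_i,\fh_{i-1},\cL^i)
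\end{equation}
has a continuous version, which is a KPZ fixed point started from $f_i$. For every $s\in\Q$,
\begin{equation}\label{Rule2}
\big(\cK_{s,s+t}f_i\big)_{i\leq k,\,t\in\Q_{>0}}\stackrel{dist.}{=}\big(\fh_i(\cdot,t)\big)_{i\leq k,\,t\in\Q_{>0}}\,.
\end{equation}
Moreover, $\cK$ is the only monotone flow, in law, that satisfies \eqref{Rule2} for all ordered families.
\end{thm}

\begin{thm}\label{Props}
The flow $\cK$ has the following properties.
\begin{itemize}
\item[(i)] Almost surely, $\cK_{s,t}(f\vee f')=\cK_{s,t}f\vee\cK_{s,t}f'$ for all $f,f'\in\cS$.
\item[(ii)] Its law is invariant under rational translations of space, time and height, and under 1:2:3 scaling by a rational factor.
\item[(iii)] Let $f\in\cC$, $y\in\R$ and $u>0$. With positive probability, $\cK_{s,t}(f+u)=\cK_{s,t}f$ on a neighbourhood of $y$. As $u\to\infty$, the pair $(\cK_{s,t}f,\cK_{s,t}(f+u)-u)$ converges in finite dimensional distributions to two independent copies of $f\cL_{s,t}$.
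\end{itemize}
\end{thm}

\begin{rem}
By (iii), $\cK$ is not of the form $f\mapsto f\cL_{s,t}$. The rule \eqref{Rule} shows that separate heights use independent randomness, as predicted in \cite{DZ}. We do not define a three-dimensional noise in a formal sense.
\end{rem}

\section{Monotonicity, Absorption and Crossings}

We repeatedly use an elementary fact:
\begin{equation}\label{Match}
\mbox{if $X\leq Y$ a.s. and $X$ stochastically dominates $Y$, then $X=Y$ a.s.}
\end{equation}

\begin{prop}\label{Basic}
Let $\Phi$ be a monotone flow and $f\in\cS\cup\cN$.
\begin{itemize}
\item[(i)] $\Phi_{s,t}f$ is a.s. continuous and has the law of $f\cL_{s,t}$. Also, \eqref{Ext} holds a.s. for $f\in\cN$.
\item[(ii)] $\Phi_{r,t}f=\Phi_{s,t}\Phi_{r,s}f$ a.s.
\item[(iii)] Let $f_n\in\cS$ converge to $f$ at every point where $f$ is finite, and suppose that $f_n\cL_{s,t}(y)\to f\cL_{s,t}(y)$ in law. Then $\Phi_{s,t}f_n(y)\to\Phi_{s,t}f(y)$ in probability.
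\end{itemize}
\end{prop}

\begin{pf}
The set $\{g\in\cN:g\prec f\}$ is countable and closed under maxima, so it has an increasing cofinal sequence $g_n$. By Dini's theorem, $g_n\cL_{s,t}\uparrow f\cL_{s,t}$ locally uniformly. The laws of $\Phi_{s,t}g_n$ are therefore tight. Hence a.s. this increasing sequence has a relatively compact subsequence, and so converges locally uniformly. Together with \eqref{Match}, this gives (i).

If $g\prec\Phi_{r,s}f$, then $g\prec\Phi_{r,s}g_n$ for some $n$, and so $\Phi_{s,t}g\leq\Phi_{r,t}f$. Thus $\Phi_{s,t}\Phi_{r,s}f\leq\Phi_{r,t}f$. Both sides have the same law by (i) and independence, which proves (ii).

In (iii), each $g\prec f$ satisfies $g\prec f_n$ for large $n$, so $\liminf\Phi_{s,t}f_n(y)\geq\Phi_{s,t}f(y)$. Combined with convergence in law, this forces convergence in probability.
\end{pf}

We need two known results on ASEP.
\begin{itemize}
\item[(A)] In the basic coupling, start finitely many solutions at times $s_i$ from approximations of $f_i\in\cC\cup\cN$. They converge jointly, in finite dimensional distributions, to the fields $f_i\cL_{s_i,t}(y)$ \cite{ACH1,ACH2}.
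\item[(B)] Start ASEP from independent steps that equal $+1$ with probability $\rho\in[1/4,3/4]$. This law is stationary. For every $q$, the centred height increment along the characteristic direction over a time $t\geq1$ has $L^q$ norm at most $C_qt^{1/3}$. This follows from the tail bounds of \cite{LS}.
\end{itemize}

\begin{prop}\label{Subseq}
Every sequence $\ep\to0$ has a subsequence along which the variables $\Phi^\ep_{s,t}g^\ep(y)$, with $g\in\cN$ and $s,t,y\in\Q$, converge jointly to those of a monotone flow $\Phi$. If $f^\ep$ approximates $f\in\cC$, then $\Phi^\ep_{s,t}f^\ep(y)$ converges jointly with them to $\Phi_{s,t}f(y)$.
\end{prop}

\begin{pf}
A single solution has the same law in both couplings, so (A) gives tightness and the marginals. Independence passes to the limit. So does monotonicity, since a height function above $g$ is above $g^\ep$. For the same reason, any joint limit point of $\Phi^\ep_{s,t}f^\ep(y)$ is at least $\Phi_{s,t}g(y)$ for all $g\prec f$. It has the law of $\Phi_{s,t}f(y)$ by (A), and we apply \eqref{Match}.
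\end{pf}

We call such a $\Phi$ a limit flow.

\subsection{Ordered Profiles}

We first show that absorption does not lower the height in law. We then show that a limit flow lies above the absorbed solution.

\begin{prop}\label{Mass}
Let $f,f'\in\cC$, and let $H$ be a KPZ fixed point started from $f'$, independent of $\cL$. Then $\cT(f,H,\cL)(y,t)$ stochastically dominates $f\cL_{0,t}(y)$.
\end{prop}

\begin{pf}
We may assume that $H(\cdot,r)=f'\cL'_{0,r}$ for an independent landscape $\cL'$. Fix $\alpha>0$, and put $s_j=jt/n$ and $H_j=H(\cdot,s_j)$. We absorb only at the times $s_j$:
$$u_0=f-\alpha\,,\qquad u_j^\circ=u_j|_{\{u_j>H_j\}}\,,\qquad u_{j+1}=u_j^\circ\cL_{s_j,s_{j+1}}\,.$$
Let $v_j=u_j\vee H_j=u_j^\circ\vee H_j$. Then
$$v_{j+1}=u_j^\circ\cL_{s_j,s_{j+1}}\vee H_j\cL'_{s_j,s_{j+1}}\,.$$
Events of the form $\{u\cL_{s,s'}\leq\phi\}$ are positively correlated, by Harris' inequality for last-passage percolation and passage to the limit. Hence, conditionally on the past at time $s_j$, for any function $\phi$,
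$$\P(v_{j+1}\leq\phi)=\P(u_j^\circ\cL_{s_j,s_{j+1}}\leq\phi)\,\P(H_j\cL_{s_j,s_{j+1}}\leq\phi)\leq\P(v_j\cL_{s_j,s_{j+1}}\leq\phi)\,.$$
Take $\phi=c-\cL''(\cdot,s_{j+1};y,t)$, where $\cL''$ is a third independent landscape; at the last step take $\phi=c-\fd_y$. We find that $\P(v_j\cL''_{s_j,t}(y)\leq c)$ is nonincreasing in $j$, and therefore
\begin{equation}\label{Dom}
\P(v_n(y)\leq c)\leq\P(f\cL_{0,t}(y)-\alpha\leq c)\,.
\end{equation}

Suppose that $u_n(y)>H(y,t)$. Choosing near maximizers backwards, we find $x_0,\dots,x_n=y$ such that the sums
$$S_j=f(x_0)-\alpha+\sum_{i<j}\cL(x_i,s_i;x_{i+1},s_{i+1})$$
satisfy $S_j>H_j(x_j)$ for all $j$, and $S_n>u_n(y)-\alpha$. Join these points by geodesics to form a path $\pi$. For each $r\in(0,t)$ we have $H(y,t)\leq f\cL_{0,r}(\pi(r))+\cL(\pi(r),r;y,t)$. By \eqref{Shape}, $\pi$ therefore stays in a random compact set that does not depend on $n$. For $r\in[s_{j-1},s_j)$, again by \eqref{Shape},
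\begin{align*}
\ell_\pi(r)-\alpha&=S_j-\cL(\pi(r),r;x_j,s_j)\\
&\geq H(x_j,s_j)+\frac nt(\pi(r)-x_j)^2-o(1)\ \geq\ H(\pi(r),r)-o(1)\,.
\end{align*}
The errors vanish uniformly as $n\to\infty$, the last one because $H$ is bounded and uniformly continuous on compact sets. So $\pi$ survives when $n$ is large. It follows that $v_n(y)\leq\cT(f,H,\cL)(y,t)$ for all large $n$. We conclude by using \eqref{Dom} and letting $\alpha\to0$.
\end{pf}

Let $\fb^{\mu,\ep}$ be the rescaled stationary solution with $\rho=\frac12+\frac14\mu\ep^{1/2}$. By (A), (B) and Kolmogorov's criterion, it converges in law, locally uniformly in space and time. The limit $\fb^\mu$ is the KPZ fixed point started from a Brownian motion with drift $\mu$. (All our Brownian motions have variance $2$ per unit length.) The same criterion shows that the oscillation of $\fb^0$ on a compact set has all moments.

By shear invariance, $\fb^\mu(x,t)$ has the law of $\mu x+\mu^2t/4+\fb^0(x+\mu t/2,t)$. The maximum of $O(\mu)$ identically distributed integrable variables is $o(\mu)$ in probability. Hence, for $K$ compact, $r>0$ and both choices of sign,
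\begin{equation}\label{Steep}
\sup_{(x,t)\in K}\big\{\fb^{\mp\mu}(x\pm r,t)-\fb^{\mp\mu}(x,t)\big\}\to-\infty\quad\mbox{in probability, as }\mu\to\infty\,.
\end{equation}

\begin{lem}\label{Approx}
Let $f_1\leq\dots\leq f_k$ be in $\cC$. There are random approximations $f_1^\ep\leq\dots\leq f_k^\ep$ such that the solution started from $f_i^\ep$ converges in law, locally uniformly on $\R\times[0,\infty)$, to the KPZ fixed point started from $f_i$.
\end{lem}

\begin{pf}
Fix $n$. Let $f_i^{\ep,n}$ be a rescaled simple random walk, started near $f_i(0)+3i/n$ and conditioned to stay within $1/n$ of $f_i+3i/n$ on $[-n,n]$. Use the same steps for all $i$ outside this interval, so that the walks are ordered. The conditioning has probability bounded below as $\ep\to0$, so the solution inherits the tightness of $\fb^{0,\ep}$.

By (A), its limit points are KPZ fixed points. Their initial data are within $(3k+1)/n$ of $f_i$ on $[-n,n]$, and have a linear upper bound that is tight in $n$. By \eqref{Shape}, these fields converge as $n\to\infty$ to the KPZ fixed point started from $f_i$. Now let $n=n(\ep)\to\infty$ slowly enough.
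\end{pf}

\begin{prop}[Absorption]\label{Ordered}
The recursion \eqref{Rule} has continuous versions, which are KPZ fixed points. For every $p\geq0$, every limit flow satisfies \eqref{Rule2}.
\end{prop}

\begin{pf}
Take $s=0$ and the data of Lemma \ref{Approx}. Let $\Pi^1,\dots,\Pi^k$ be independent sets of clocks for the basic coupling. At site $x$, let the $i$th solution use $\Pi^j$, where $j$ is the least index whose solution has the same height at $x$. The resulting $(\fh_1^\ep,\dots,\fh_k^\ep)$ has the same jump rates, hence the same law, as under the independent clocks. With each $\Pi^i$ we also run, in the basic coupling, the narrow wedges from rational space-time points and stationary solutions $\fb^{\mu,\ep}$, $\mu\in\ZZ$.

Pass to a subsequence and a Skorokhod representation. The wedges converge at rational points to independent landscapes $\cL^i$. The stationary solutions converge locally uniformly. So does each $\fh^\ep_i$, to a KPZ fixed point $\fh_i$ started from $f_i$. By (A), $\fh_1(\cdot,t)=f_1\cL^1_{0,t}$.

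Fix $i\geq2$ and let $O=\{\fh_i>\fh_{i-1}\}$. We claim that every $(x_0,t_0)\in O$ has a neighbourhood in which
\begin{equation}\label{Local}
\fh_i(y,t)\geq\fh_i(x,s)+\cL^i(x,s;y,t)\quad\mbox{whenever }s<t\,.
\end{equation}
Choose a rational $r>0$ with $[x_0-2r,x_0+2r]\times\{t_0\}\subset O$. By \eqref{Steep} there is $\mu$ such that the stationary solutions driven by $\Pi^i$ satisfy
\begin{equation}\label{Sides}
\fb^{\mp\mu}(x_\pm,t')-\fb^{\mp\mu}(x,s)<\fh_i(x_\pm,t')-\fh_i(x,s)
\end{equation}
for $x_\pm=x_0\pm r$, $x=x_0$ and $s=t'=t_0$. By continuity we can make $x_\pm$ rational and keep \eqref{Sides} for all $(x,s)$ near $(x_0,t_0)$ and all $t'$ near $t_0$.

Take rational $(x,s)$ and $(y,t)$ near $(x_0,t_0)$. Let $v^\ep$ be the narrow wedge solution driven by $\Pi^i$, with its tip on $\fh_i^\ep$ at $(x,s)$. By monotonicity and shift commutativity of the basic coupling,
$$v^\ep\leq\fh^\ep_i(x,s)+\fb^{\mp\mu,\ep}-\fb^{\mp\mu,\ep}(x,s)+O(\ep^{1/2})\,.$$
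So for small $\ep$, \eqref{Sides} gives $v^\ep\leq\fh_i^\ep$ on the two sides of the box $[x_-,x_+]\times[s,t]$. This inequality also holds at time $s$. Inside the box $\fh_i^\ep>\fh_{i-1}^\ep$, so both $v^\ep$ and $\fh_i^\ep$ use $\Pi^i$ there, and their order is preserved. Letting $\ep\to0$ gives \eqref{Local} at rational points, and continuity gives the claim.

Let $\pi$ survive for $(f_i,\fh_{i-1},\cL^i)$, with margin $\alpha>0$. Suppose that $\pi|_{[0,r]}$ lies in $O$. By compactness, \eqref{Local} applies along a fine partition of $[0,r]$, and gives
$$\fh_i(\pi(r),r)\geq\ell_\pi(r)\geq\fh_{i-1}(\pi(r),r)+\alpha\,.$$
Thus the continuous function $\fh_i-\fh_{i-1}$ never reaches $\alpha/2$ along $\pi$, and the display holds up to the final time. This proves that $\fh_i\geq\cT(f_i,\fh_{i-1},\cL^i)$.

By induction, $\fh_{i-1}$ is a function of $\cL^1,\dots,\cL^{i-1}$, so it is independent of $\cL^i$. Proposition \ref{Mass} and \eqref{Match} now show that $\fh_i=\cT(f_i,\fh_{i-1},\cL^i)$ a.s. at each point. Finally, Proposition \ref{Subseq} identifies the law of $(\fh_i)$ with that given by the limit flow.
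\end{pf}

\subsection{Profiles that Cross}

From now on $\Psi$ is a fixed limit flow for $p=0$. The next result lets us study the upper envelope of two profiles inside a directed landscape.

\begin{prop}[Crossing Comparison]\label{Crossing}
Almost surely $\Psi_{s,t}(g\vee g')=\Psi_{s,t}g\vee\Psi_{s,t}g'$ for all $g,g'\in\cN$. Let $f_1,\dots,f_k\in\cC$ be random and independent of $\Psi$. Then $(f_i,\Psi_{s,t}f_i)_{i\leq k}$ can be coupled with directed landscapes $\cL^{ij}=\cL^{ji}$, each independent of $(f_1,\dots,f_k)$, so that for $i\neq j$,
$$\Psi_{s,t}f_j\leq\Psi_{s,t}f_i=f_i\cL^{ij}_{s,t}\quad\mbox{on the set }\{f_i\cL^{ij}_{s,t}>f_j\cL^{ij}_{s,t}\}\,.$$
\end{prop}

\begin{pf}
Let $h_1,h_2$ be lattice solutions with $p=0$, and let $F=h_1\vee h_2$. Consider a ring of $Q^-(x,F(x))$. If $F$ has a local maximum at $x$, then so does each $h_i$ that equals $F$ there, and $F(x)$ decreases by $2$. Otherwise some $h_i$ equals $F(x)+1$ at a neighbour of $x$, and $F(x)$ does not change. Other rings at $x$ do not affect $F$. Hence $F$ is the solution started from the maximum, which gives the first assertion.

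Let $\Pi(x)$ be the set of times $t\in Q^-(x,F_{t-}(x))$. These point processes have constant intensity and no common points, so they are independent Poisson processes, independent of the initial data. Let $\tilde h_1,\tilde h_2$ be driven by $\Pi$ in the basic coupling, from the same data as $h_1,h_2$. A ring of $\Pi(x)$ replaces $u(x)$ by $\max u(x\pm1)-1$, for each of $u=F,\tilde h_1,\tilde h_2$. In particular $F=\tilde h_1\vee\tilde h_2$. We claim that at all times
\begin{equation}\label{Contact}
\tilde h_i(x)=F(x)\quad\Longrightarrow\quad h_i(x)=F(x)\,.
\end{equation}
A ring at a height other than $F(x)$ preserves \eqref{Contact}. Suppose that $\tilde h_i(x)=F(x)$ just after a ring of $\Pi(x)$. Then $\tilde h_i(x')=F(x')=F(x)+1$ for a neighbour $x'$. By induction $h_i(x')=F(x)+1$, so $h_i(x)\geq F(x)$, and \eqref{Contact} is preserved.

Apply this to each pair of indices and take a joint subsequential limit, using (A) and Proposition \ref{Subseq}. We obtain the assertion at rational points, and then everywhere by continuity.
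\end{pf}

\section{Proof of the Theorems}

\subsection{Brownian Comparison near a Crossing}

Let $B_1,\dots,B_k$ be independent two-sided Brownian motions with drifts $\mu_1<\dots<\mu_k$, and put
\begin{equation}\label{SH}
W_i(x):=B_1(x)+\sup_{y_{i-1}\leq\dots\leq y_1\leq x}\ \sum_{j<i}(B_{j+1}-B_j)(y_j)\,.
\end{equation}
The increments of $(W_1,\dots,W_k)$ form the stationary horizon. We use the following facts from Theorem 2.1 and Appendix D of \cite{BSS}, all about increments. Each $W_i$ is a Brownian motion with drift $\mu_i$. Each pair $(W_i,W_j)$ is a stationary horizon with drifts $\mu_i,\mu_j$. The joint law is invariant under $W_i\mapsto W_i\cL_{s,t}$, and is the only invariant law with these asymptotic slopes. By uniqueness, the reflection $x\mapsto-x$ gives a stationary horizon with the order of the indices reversed.

We also use two classical bounds for independent driftless Brownian motions $\beta_j$ started at zero. For some fixed integer $m$ and all $t\geq1$,
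\begin{align}
\P\big(\beta_1\leq\beta_2+1\mbox{ and }\beta_2\leq\beta_3+1\mbox{ on }[0,t]\big)&\leq Ct^{-3/2}\,,\label{Three}\\
\P\big(\max_{1\leq j\leq m}\beta_j\leq\beta_0+1\mbox{ on }[0,t]\big)&\leq Ct^{-5}\,.\label{Pursuit}
\end{align}
The first is the survival probability in a planar cone of angle $\pi/3$ \cite{Sp}. The second holds because the decay exponent in the Brownian pursuit problem tends to infinity with $m$ \cite{Ke,LiSh}.

Fix $k$, and rational numbers $T,\sigma>0$ and $y$. For small $\delta$ set
$$R=\delta^{-1/(100m)}\,,\qquad w=R\delta^{2/3}\,,\qquad\eta=R\delta^{1/3}\,.$$
A quantity is negligible if it is $O(\delta^q)$ for every $q$. All estimates below are uniform in $s\in[0,T]\cap\Q$ and $\theta\in[\sigma,T+\sigma]$.

Take $\mu_i=i$, let $U_1,\dots,U_k$ be independent standard normal variables, independent of the rest, and define
\begin{equation}\label{Data}
f_i^0:=W_i-W_i(0)+U_i\,,\qquad f_i:=\Psi_{0,s}f_i^0\,.
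\end{equation}
(Evolution over an empty time interval is the identity.) Each $f_i$ has the increments of a Brownian motion with drift $i$. Couple these profiles with landscapes $\cL^{ij}$ by Proposition \ref{Crossing}, and let $\cF$ be the $\sigma$-algebra generated by all these objects.

For $i<j$, the function $f_j^0\cL^{ij}_{0,s}-f_i^0\cL^{ij}_{0,s}$ is continuous and nondecreasing, with range $\R$. Since $U_j-U_i$ has a density, it a.s. has a unique zero $Z_{ij}=Z_{ji}$. Proposition \ref{Crossing} gives
\begin{equation}\label{LeftRight}
f_j\leq f_i=f_i^0\cL^{ij}_{0,s}\ \mbox{ on }(-\infty,Z_{ij}]\,,\qquad f_i\leq f_j=f_j^0\cL^{ij}_{0,s}\ \mbox{ on }[Z_{ij},\infty)\,.
\end{equation}

\begin{lem}\label{Key}
Let $G=\fd_y\cL_{0,\theta}$, with $\cL$ independent of $\cF$. For $i\neq j$, let $E_{ij}$ be the event that $|Z_{ij}|\leq R$ and
$$(f_i+G)(x)\leq(f_i+G)(Z_{ij})+4\eta\quad\mbox{for all }|x-Z_{ij}|\leq1\,.$$
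Then $\P(E_{ij})\leq CR^{12}\delta^{2/3+1/(3m)}$.
\end{lem}

\begin{pf}
The case $j<i$ is the mirror image of the case $i<j$, so assume that $i<j$.

{\it Step 1: comparison.} Run an independent stationary horizon with drifts $-R^2$ and $R^2$ in the landscape $\cL$ up to time $\theta$, and call the results $G^-$ and $G^+$. By \eqref{Shape}, outside a negligible event, the maximizers defining $G^\pm(\mp2R)$ are located at $\pm R^2\theta/2+O(R)$. They are thus to the right of $y$ for $G^+$ and to the left of $y$ for $G^-$. The maximizer for $G$ is always $y$.

By Propositions 2 and 3 of \cite{Pi}, the rightmost maximizer is nondecreasing in the endpoint, and a solution whose maximizer at $x'$ is to the left of that of another solution at $x<x'$ has the smaller increment over $[x,x']$. Hence
\begin{equation}\label{Sandwich}
G^-(x')-G^-(x)\leq G(x')-G(x)\leq G^+(x')-G^+(x)\quad\mbox{for }-2R\leq x<x'\leq2R\,.
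\end{equation}
In particular, outside a negligible event,
\begin{equation}\label{Osc}
\mbox{$f_i$ and $G$ oscillate by at most $\eta$ on each interval of length $4kw$ in $[-2R,2R]$.}
\end{equation}
Let $\tau=R^{-4}$. For $z\in w\ZZ$ with $|z|\leq R+w$, define
\begin{align*}
A_z^-&:=\{f_i(x)-f_i(z)+G^+(x)-G^+(z)\leq6\eta\mbox{ for all }x\in[z-\tau,z]\}\,,\\
A_z^+&:=\{f_i(x)-f_i(z)+G^-(x)-G^-(z)\leq6\eta\mbox{ for all }x\in[z,z+\tau]\}\,,
\end{align*}
and $C_z:=\{z\leq Z_{ij}<z+w\}$. By \eqref{Sandwich} and \eqref{Osc}, up to a negligible event $E_{ij}$ is contained in the union of the $O(\delta^{-2/3})$ events $C_z\cap A_z^-\cap A_z^+$.

By \eqref{SH}, the increments of $G^+$ to the left of $z$ are independent of those of $G^-$ to the right of $z$. So $A_z^-$ and $A_z^+$ are independent given $\cF$. With $q_z=\P(A_z^+\mid\cF)$, Markov's inequality gives
\begin{equation}\label{Split}
\P(C_z\cap A_z^-\cap A_z^+)\leq\eta^{1/m}\,\P(C_z\cap A_z^-)+\eta^{-1}\,\E q_z^m\,.
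\end{equation}

All drifts below are at most $R^2$ in size. On an interval of length $\tau$ their Girsanov density has bounded moments, so removing them costs a factor $R$ and a negligible additive error. We write $\zeta=\eta/\sqrt\tau=R^3\delta^{1/3}$.

{\it Step 2: the right side.} The moment $\E q_z^m$ is the probability that $m$ independent copies of $G^-(z+\cdot)-G^-(z)$ all stay below $6\eta+f_i(z)-f_i(z+\cdot)$ on $[0,\tau]$. By \eqref{Pursuit},
$$\E q_z^m\leq CR\zeta^{10}\,.$$

{\it Step 3: the left side.} By \eqref{LeftRight}, on $C_z$ we may replace $f_i$ by $f_i^0\cL^{ij}_{0,s}$ in the definition of $A_z^-$. Call the resulting event $\tilde A_z$; it does not involve the $U$'s. Let
$$D=(f_j^0\cL^{ij}_{0,s}-U_j)-(f_i^0\cL^{ij}_{0,s}-U_i)\,.$$
On $C_z$ we have $D(z)\leq U_i-U_j\leq D(z+w)$. The variable $U_i-U_j$ is independent of $(D,\tilde A_z)$ and has density at most $1$. Therefore
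$$\P(C_z\cap A_z^-)\leq\E\big[D(z+w)-D(z)\,;\,\tilde A_z\big]\,.$$
By stationarity and \eqref{SH}, the increments of $f_i^0\cL^{ij}_{0,s}$ and of $D$ are jointly distributed as those of $B$ and of $x\mapsto\sup_{x'\leq x}(B'-B)(x')$, for independent Brownian motions $B,B'$ with drifts $i,j$.

Up to a negligible error we may assume that $B'-B$ oscillates by at most $\eta$ on $[z,z+w]$. Then $D(z+w)-D(z)\leq\eta$, and this increment vanishes unless
$$B'(x)-B'(z)\leq B(x)-B(z)+\eta\quad\mbox{for all }x\leq z\,.$$
The event $\tilde A_z$ says that $B(x)-B(z)\leq G^+(z)-G^+(x)+6\eta$ on $[z-\tau,z]$. So three independent Brownian motions stay ordered, up to $6\eta$, over a length $\tau$. By \eqref{Three},
$$\P(C_z\cap A_z^-)\leq C\eta R\zeta^3\,.$$

Summing \eqref{Split} over $z$, we obtain $\P(E_{ij})\leq CR^{12}\delta^{2/3+1/(3m)}+CR^{30}\delta^{7/3}$. The first term dominates.
\end{pf}

\subsection{Proof of Theorems \ref{Conv} and \ref{Char}}

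By Propositions \ref{Subseq} and \ref{Ordered}, limit flows exist along subsequences for every $p$, and all of them satisfy \eqref{Rule2}. Both theorems therefore follow, with $\cK=\Psi$, from the next proposition.

\begin{prop}\label{Unique}
Let $\Phi$ be a monotone flow such that $(\Phi_{s,t}f_i)_i$ and $(\Psi_{s,t}f_i)_i$ have the same law for all $s<t$ and all $f_1\leq\dots\leq f_k$ in $\cC$. Then $\Phi$ and $\Psi$ have the same law.
\end{prop}

\begin{pf}
By independence of increments and Proposition \ref{Basic}(ii), it is enough to treat one time interval, which we take to be $[0,T]$. Let $\Phi$, $\Psi$ and the data $f^0$ of \eqref{Data} be independent. Fix a finite set $P\subset\Q$, let $\chi=\arctan$, and put
$$Y^s:=\Big(\chi\big(\Phi_{s,T+\sigma}\Psi_{0,s}f_i^0(y)\big)\Big)_{i\leq k,\,y\in P}\,.$$
Let $\Lambda(f^0,Y)$ be bounded, measurable and uniformly Lipschitz in $Y$. We claim that for $\delta=T/N$ and $s\in\{0,\delta,\dots,T-\delta\}$,
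\begin{equation}\label{OneStep}
\big|\E\Lambda(f^0,Y^s)-\E\Lambda(f^0,Y^{s+\delta})\big|\leq C\delta^{1+1/(5m)}\,.
\end{equation}

{\it Step 1: sorting.} Let $f_i$, $Z_{ij}$ and $\cF$ be as in the previous subsection, with the increments of both flows after time $s$ independent of $\cF$. Write $\Phi^+=\Phi_{s+\delta,T+\sigma}$. The coordinates of $Y^s$ and of $Y^{s+\delta}$ are $\chi(\Phi^+\Theta f_i(y))$, with $\Theta=\Phi_{s,s+\delta}$ and $\Theta=\Psi_{s,s+\delta}$ respectively.

Let $o_1\leq\dots\leq o_k$ be the pointwise order statistics of $f_1,\dots,f_k$. Fix $i$, and let $I$ range over the components of $\R\setminus\{Z_{ij}:j\neq i\}$. By \eqref{LeftRight}, each $f_j$ stays weakly on one side of $f_i$ throughout $I$. Hence $f_i=o_{r(I)}$ on $I$, for an $\cF$-measurable rank $r(I)$. Let
$$J(I):=\{x\in(-R,R)\,:\,[x-w,x+w]\subset I\}\,,\qquad\cJ:=\bigcup_IJ(I)\,,$$
and discard those $I$ for which $J(I)$ is empty. Put $a_i=\Theta f_i$. Define three more functions, equal to $-\infty$ off $\cJ$, by
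$$a_i'=\Theta f_i\,,\qquad c_i=\Theta(f_i|_I)\,,\qquad\hat a_i=\Theta o_{r(I)}\qquad\mbox{on }J(I)\,.$$
By hypothesis, the conditional law of $(\hat a_1,\dots,\hat a_k)$ given $\cF$ is the same for both choices of $\Theta$. So \eqref{OneStep} follows if, for both choices and all $i$ and $y$,
\begin{equation}\label{Goal}
\E\big|\chi(\Phi^+a_i(y))-\chi(\Phi^+\hat a_i(y))\big|\leq C\delta^{1+1/(5m)}\,.
\end{equation}

{\it Step 2: reduction to marginals.} For a random $u\in\cS$ independent of $\Phi^+$, Proposition \ref{Basic}(i) gives
$$\Gamma(u):=\E\chi(\Phi^+u(y))=\E\chi\big(\sup(u+G)\big)\,.$$
Here $G$ is an independent copy of $\cL(\cdot,s+\delta;y,T+\sigma)$, which has the law in Lemma \ref{Key} with $\theta=T+\sigma-s-\delta$. We have $a_i\geq a_i'\geq c_i$ and $\hat a_i\geq c_i$. Since $\Phi^+$ preserves order, the left side of \eqref{Goal} is at most
\begin{equation}\label{ThreeTerms}
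[\Gamma(a_i)-\Gamma(a_i')]+[\Gamma(a_i')-\Gamma(c_i)]+[\Gamma(\hat a_i)-\Gamma(c_i)]\,.
\end{equation}
Each of the last two brackets is at most
\begin{equation}\label{Locality}
\E\sum_I\Big[\chi\Big(\sup_{J(I)}(\Theta u+G)\Big)-\chi\Big(\sup_{J(I)}(\Theta(u|_I)+G)\Big)\Big]\,,
\end{equation}
with $u=f_i$ and $u=o_{r(I)}$ respectively. Each term in \eqref{Locality}, and in the first bracket of \eqref{ThreeTerms}, involves the image under $\Theta$ of just one $\cF$-measurable profile. In all these terms we may therefore replace $\Theta$ by the action of an independent $\cL_{s,s+\delta}$.

Let $u$ be any of the $f_j$ or $o_j$. An increment of an order statistic is bounded in size by the largest increment of the $f_j$. So, outside a negligible event,
$$|u(x')-u(x)|\leq R^{1/4}\big(\delta^{1/3}+|x'-x|^{1/2}\big)+(k+1)|x'-x|\quad\mbox{for }|x|\leq R,\ x'\in\R\,.$$
Combine this with \eqref{Shape}. Outside a negligible event, for all $|x|\leq R$, the maximizers defining $u\cL_{s,s+\delta}(x)$ lie within $w$ of $x$, and
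\begin{equation}\label{Small}
|u\cL_{s,s+\delta}(x)-u(x)|\leq\eta\,.
\end{equation}
In particular \eqref{Locality} is negligible.

{\it Step 3: the crossings.} The first bracket of \eqref{ThreeTerms} equals
$$\E\big[\chi(\sup_\R V)-\chi(\sup_\cJ V)\big]\,,\qquad V:=f_i\cL_{s,s+\delta}+G\,.$$
The first summand of $V$ has Brownian increments and $G$ decays parabolically. So, outside a negligible event, $V$ attains its maximum at some $|x^*|\leq R/2$, and \eqref{Osc} and \eqref{Small} hold.

There is a point of $\cJ$ within $2kw$ of $x^*$, so the two suprema differ by at most $4\eta$. If they differ at all, then $|x^*-Z_{ij}|\leq w$ for some $j\neq i$. In that case, for $|x|\leq R$,
$$(f_i+G)(x)\leq(f_i+G)(x^*)+2\eta\leq(f_i+G)(Z_{ij})+4\eta\,,$$
and $E_{ij}$ occurs. By Lemma \ref{Key}, the bracket is at most $CR^{13}\delta^{1+1/(3m)}\leq C\delta^{1+1/(5m)}$. This proves \eqref{Goal}, and hence \eqref{OneStep}.

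Sum \eqref{OneStep} over $s$ and let $N\to\infty$. We find that $(f^0,Y^0)$ and $(f^0,Y^T)$ have the same law. For $u\in\cC$, the marginals show that $\Phi_{T,T+\sigma}u(y)\to u(y)$ in probability as $\sigma\to0$. Therefore, for almost every value of $f^0$,
\begin{equation}\label{AE}
(\Phi_{0,T}f_i^0)_{i\leq k}\stackrel{dist.}{=}(\Psi_{0,T}f_i^0)_{i\leq k}\,.
\end{equation}

{\it Step 4: general data.} Take rational $x_1\leq\dots\leq x_k$ and $u_1,\dots,u_k$. Let $\phi_i(x)=u_i-n(x-x_i)^2$ on $[-n,n]$, continued with slope $i$ on both sides. Let $e(x)=(1+\mathrm{dist}(x,[-n,n]))/n$. With positive probability, for all $i$,
$$|B_i-\phi_i+\phi_i(0)|\leq e\ \mbox{ on }\R\qquad\mbox{and}\qquad|U_i-\phi_i(0)|\leq1/n\,.$$
Each $\phi_{j+1}-\phi_j$ is nondecreasing and has slope $1$ outside $[-n,n]$. So on this event, for $n\geq2$ and $x'\leq x$,
$$(B_{j+1}-B_j)(x')\leq(B_{j+1}-B_j)(x)+4e(x)\,.$$
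By \eqref{SH} we get $0\leq W_i-B_i\leq4ke$, and hence $|f_i^0-\phi_i|\leq Ce$.

For each $n$ we can thus choose deterministic data that satisfy both this bound and \eqref{AE}. By \eqref{Shape}, they converge to $\fd_{x_i}+u_i$ in the sense of Proposition \ref{Basic}(iii). So $\Phi_{0,T}$ and $\Psi_{0,T}$ have the same joint law on single narrow wedges.

Finally, let $g=\max_i(\fd_{x_i}+u_i)\in\cN$. The function $\max_i\Phi_{0,T}(\fd_{x_i}+u_i)$ is at most $\Phi_{0,T}g$. By what we just proved and Proposition \ref{Crossing}, it has the law of $\Psi_{0,T}g$, which is also the law of $\Phi_{0,T}g$. By \eqref{Match} it equals $\Phi_{0,T}g$. Both maps are therefore determined in the same way by their values on single narrow wedges, and so they have the same law.
\end{pf}

\subsection{Proof of Theorem \ref{Props}}

By Proposition \ref{Crossing} and \eqref{Ext}, almost surely, for all $f\in\cS$,
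$$\cK_{s,t}f=\sup\{\cK_{s,t}(\fd_x+u)\,:\,x,u\in\Q,\ u<f(x)\}\,,$$
which gives (i).

Each transformation in (ii) preserves the law of the directed landscape and maps surviving paths to surviving paths. It therefore turns $\cK$ into a monotone flow that satisfies \eqref{Rule2}, and the uniqueness in Theorem \ref{Char} applies.

For (iii), take $s=0$ and use \eqref{Rule} with $f_1=f$ and $f_2=f+u$. By \eqref{Absorb},
$$f\cL^1_{0,t}\leq\fh_2(\cdot,t)\leq f\cL^1_{0,t}\vee(f\cL^2_{0,t}+u)\,.$$
So $\fh_2(\cdot,t)=\fh_1(\cdot,t)$ near $y$ on the event $\{f\cL^1_{0,t}(y)>f\cL^2_{0,t}(y)+u\}$. This event has positive probability, because the landscapes are independent and the Tracy--Widom variable $\cL^1(y,0;y,t)$ is unbounded above.

Next, the geodesic that realizes $f\cL^2_{0,t}(y)$ has bounded running height, so it survives once $u$ is large enough. Hence $\fh_2(y,t)-u=f\cL^2_{0,t}(y)$ with probability tending to one as $u\to\infty$. Since $\fh_1$ depends only on $\cL^1$, this completes the proof.\hfill$\Box$

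\end{document}
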